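\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,booktabs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}{Claim}[thm]

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\bl}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{An explicit upper bound on three-color Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Erd\H{o}s--Szekeres argument gives $R(k,k,k)\leq 27^k$. Balister et al.\ recently lowered the base of this exponential by a very small amount. We prove a multicolor version of the optimized book algorithm of Gupta, Ndiaye, Norin and Wei, in which a step in one color also reweights the pages of the books in the other colors. We use it to
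\begin{itemize}
\item show that for all sufficiently large $k$
$$R(k,k,k)\leq (21.5)^k,$$
\item extend the two-color bound $(3.8)^{k+o(k)}$, with the usual multinomial factor, to colorings in which one of the two colors is split into any fixed number of colors.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

For a vector $\bl{k}=(k_1,\dots,k_r)$ of positive integers, the \emph{Ramsey number} $R(\bl{k})$ is the least $N$ such that every $r$-coloring of the edges of $K_N$ contains, for some $j$, a clique on $k_j$ vertices in color $j$. The argument of Erd\H{o}s and Szekeres~\cite{ES} shows that $R(k,\dots,k)\leq r^{rk}$.

For two colors, the first exponential improvement of this bound is due to Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS}. Gupta, Ndiaye, Norin and Wei~\cite{GNNW} recast their \emph{book algorithm} as an induction and reduced the base to $3.8$. Further improvements followed, including that of Lu and Wang~\cite{LW}, and most recently Chen, Fan and Wang~\cite{CFW} reached $3.4451$.

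Less is known for more colors. Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris, Sahasrabudhe and Tiba~\cite{BBC} proved that
$$R(k,\dots,k)\leq e^{-\delta k}r^{rk}$$
for large $k$, with $\delta=2^{-160}r^{-12}$. The dependence of $\delta$ on $r$ was improved by Narang and Tang~\cite{NT}, Yang and Mao~\cite{YM}, and Jo~\cite{Jo}. These results are aimed at large $r$, and we know of no earlier bound on $R(k,k,k)$ with a base noticeably below $27$. Our main result provides one.

\begin{thm}\label{t:main}
For all sufficiently large $k$,
$$R(k,k,k)\leq (21.5)^k.$$
\end{thm}

Our second result concerns $R(k,\ell_1,\dots,\ell_c)$. Let $\ell=\sum_j\ell_j$ and $\Theta(\bl{\ell})=\ell^\ell/\prod_j\ell_j^{\ell_j}$. The Erd\H{o}s--Szekeres bound here is $\binom{k+\ell}{\ell}\Theta(\bl{\ell})$, up to a subexponential factor. For $\ell<0.69k$ it is improved in~\cite[Section 5]{GNNW} by an exponential factor which does not depend on $c$. The authors of~\cite{GNNW} explain there why their full algorithm, which reaches $\ell=k$ for two colors, does not carry over. We obtain the following.

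\begin{thm}\label{t:multi}
For every fixed positive integer $c$,
$$R(k,\ell_1,\dots,\ell_c)\leq (1.78)^k(2.134)^{\ell}\,\Theta(\bl{\ell})\,e^{o(k+\ell)}.$$
\end{thm}

This is an exponential improvement for $0.6k\leq\ell\leq1.3k$. At $\ell=k$ it replaces $4^k\Theta(\bl{\ell})$ by $(3.8)^k\Theta(\bl{\ell})$.

Neither theorem improves the known bounds on $R(k,k)$, or the known dependence of $\delta$ on $r$ as $r\to\infty$. We make no progress on these two problems.

\vskip 5pt

As in~\cite{BBC}, we build books in several colors at once, taking all the spines from a single reservoir $X$. When a vertex $x$ joins the spine of color $i$, the density of color $i$ from a vertex $x'\in X$ to the pages of that book changes by an amount $Z_i(x,x')$. The main observation of~\cite{BBC}, on which we rely, is that all mixed moments of $Z_1,\dots,Z_r$ are non-negative. This limits how often $Z_i(x,x')$ can be negative on edges $xx'$ of color $i$, but the resulting loss in the size of $X$ is very large.

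We reduce this loss by giving the pages weights. In a step of color $j$ we also shift the weights of the book of color $i\neq j$ part of the way towards $N_i(x)$. A shift by a fraction $a$ gains $aZ_i$ and costs only $O(a^2)$ in entropy. The steps in different colors then have comparable effects, and the correlation inequalities we need become elementary. We prove them in Section~\ref{s:easy}.

In Section~\ref{s:book} we turn any such inequality into a statement about books, by maximizing a score. From~\cite{GNNW} we take the idea of including a high power of the excess density in the score. Weighted vertices, unequal exponents and maximal pairs appear, for two colors and a single book, in~\cite{CFW}. In Section~\ref{s:opt} we feed bounds of the form $\log R(\bl{k})\leq\bl{\lambda}\cdot\bl{k}$ back into the argument, again following~\cite{GNNW}, and deduce Theorem~\ref{t:main} from three numerical inequalities. Theorem~\ref{t:multi} is proved in Section~\ref{s:multi}. The few numerical values we need are listed in Appendix~\ref{s:app}.

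\subsection{Notation}
The set of vertices joined to $v$ in color $j$ is $N_j(v)$. We write $N_j(S)=\bigcap_{v\in S}N_j(v)$, which is the whole vertex set if $S=\emptyset$. Logarithms are natural, $|\bl{k}|=\sum_jk_j$, and $\bl{1}_j$ is the $j$-th unit vector. For a function $g$ on a finite set $U$ let $\osc_Ug=\max_Ug-\min_Ug$.

For $0<p\leq1$ and $0\leq a\leq1$ let
$$I(p,a)=p'\log\frac{p'}{p}+(1-p')\log(1-a),\qquad\text{where } p'=p+a(1-p),$$
with $0\log0=0$. In particular $I(p,1)=\log(1/p)$. This is the relative entropy of a coin of bias $p'$ with respect to a coin of bias $p$. It is therefore non-negative and convex in $p$. As it vanishes at $p=1$, it is also non-increasing in $p$.

\section{Easy correlation bounds}\label{s:easy}

Let $A\subseteq[r]$. We say that a random vector $Z\in\bb{R}^A$ is \emph{positive} if $\E\exp(c\sum_i|Z_i|)<\infty$ for every $c<1$, and $\E\prod_iZ_i^{m_i}\geq0$ for all non-negative integers $m_i$. Expanding the exponentials in power series gives the following.

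\begin{obs}\label{o:reflect}
If $Z$ is positive and $|s_i|\leq a<1$ for all $i$, then $\E e^{\sum_is_iZ_i}\leq\E e^{a\sum_iZ_i}$.
\end{obs}

A \emph{rule} consists of a non-empty set $A\subseteq[r]$ of \emph{active} colors and, for each $j\in[r]$, a vector $\bl{a}_j=(a_{ji})_{i\in A}\in[0,1]^A$ and a number $\kappa_j>0$. We require that $a_{jj}=1$ for $j\in A$, and that
\begin{equation}\label{e:rule}
\E\min_{j\in[r]}\kappa_je^{\bl{a}_j\cdot Z}\geq1\qquad\text{for every positive }Z\in\bb{R}^A.
\end{equation}
The colors outside $A$ are \emph{passive}. Books will be built in the active colors, and $a_{ji}$ will be the strength with which a step in color $j$ reweights the pages of color $i$.

\begin{lem}\label{l:rules}
Each of the following is a rule.
\begin{enumerate}
\item $|A|=1$. The active color has $\kappa_j=1.006$. Every passive color has $\bl{a}_j=(0.7)$ and $\kappa_j=1.03$.
\item $|A|=2$. The active colors have $a_{ji}=0.4$ for $i\neq j$, and $\kappa_j=1.181$. Every passive color has $\bl{a}_j=(0.5,0.5)$ and $\kappa_j=1.094$.
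\item $|A|=r=3$. Every color has $a_{ji}=1/3$ for $i\neq j$, and $\kappa_j=1/0.63$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inequality $t\leq e^{t-1}$ with $t=a(1+bz)/b$ gives
$$1+bz\leq\frac ba\,e^{a/b-1}e^{az}\qquad\text{for }a,b>0.$$
For $b=0.9$ the constant is less than $1.006$ when $a=1$, and less than $1.03$ when $a=0.7$. As $\E(1+bZ)\geq1$, \eqref{e:rule} follows.

(2) Let $A=\{1,2\}$ and $y_i=e^{-0.8Z_i}$, and put
$$F=1+0.8\,e^{0.4(Z_1+Z_2)}(2-y_1-y_2).$$
Then $\E F\geq1$ by Observation~\ref{o:reflect}. Let
$$f=e^{-0.4(Z_1+Z_2)}F=\sqrt{y_1y_2}+0.8(2-y_1-y_2).$$
The inequality $\sqrt{y_1y_2}\leq y_1/3.2+0.8y_2$ gives $f\leq1.6-0.4875y_1$, and the inequality $y_1+y_2\geq2\sqrt{y_1y_2}$ gives $f\leq1.6-0.6\sqrt{y_1y_2}$. We have
$$\max_{t>0}\,t^g(1.6-bt)=\Bigl(\frac{1.6}{1+g}\Bigr)^{1+g}\Bigl(\frac gb\Bigr)^g,$$
which is $1.1808\ldots$ for $(g,b)=(3/4,0.4875)$ and $1.0938\ldots$ for $(g,b)=(1/4,0.6)$. Hence $f\leq1.181y_1^{-3/4}$ and $f\leq1.094(y_1y_2)^{-1/8}$. That is,
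$$F\leq1.181\,e^{Z_1+0.4Z_2}\qquad\text{and}\qquad F\leq1.094\,e^{0.5(Z_1+Z_2)}.$$
By symmetry $F\leq1.181\,e^{0.4Z_1+Z_2}$ as well, which proves \eqref{e:rule}.

(3) Let $S=Z_1+Z_2+Z_3$ and $y_i=e^{-2Z_i/3}$, and put
$$F=0.63+e^{S/3}\Bigl(0.3025\sum_i(1-y_i)+0.055\sum_{i<j}(1-y_iy_j)\Bigr).$$
Then $\E F\geq0.63$ by Observation~\ref{o:reflect}. By symmetry it suffices to show that $F\leq e^{Z_1+(Z_2+Z_3)/3}$, or equivalently that $1/y_1-e^{-S/3}F\geq0$. Write $y_1=v^2$ and $y_2y_3=y^2$ with $v,y>0$. Then $e^{-S/3}=vy$ and $y_2+y_3\geq2y$, so $1/y_1-e^{-S/3}F$ is at least
$$Q=\bigl(v^{-2}+0.3025v^2-1.0725\bigr)+y\bigl(0.605-0.63v+0.11v^2\bigr)+0.055y^2.$$
If $v\leq1.2$ then all three terms are positive. For $v\geq1.2$ we use the identity
\begin{align*}
Q={}&\bigl(v^{-1}-0.55v+0.16y\bigr)^2+\bigl(0.0275-0.056y+0.0294y^2\bigr)\\
&+\frac yv\bigl(0.11v^3-0.454v^2+0.661v-0.32\bigr).
\end{align*}
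The quadratic in $y$ has negative discriminant. So does the derivative of the cubic in $v$, and the cubic equals $0.00952$ at $v=1.2$. Thus $Q>0$ in this case too.
\end{proof}

\section{Optimizing the multicolor book algorithm}\label{s:book}

The following lemma is our main technical result. It finds one clique in each color, and bounds from below a weighted sum of the sizes of the cliques and the logarithms of the numbers of pages.

\begin{lem}\label{l:book}
Fix a rule, numbers $\beta_i>0$ and $0<p_i<1$ for $i\in A$, and numbers $\tau_j\geq0$ for $j\in[r]$. Suppose that
\begin{equation}\label{e:step}
\sum_{j\in[r]}\kappa_j\exp\Bigl(-\tau_j+\sum_{i\in A}\beta_iI(p_i,a_{ji})\Bigr)<1.
\end{equation}
Then for all $C,\delta>0$ the following holds for all sufficiently large $n$.

Consider an $r$-coloring of the complete graph on a set $V$ with $|V|\leq e^{Cn}$ and no monochromatic $K_n$. Let $X_0\subseteq V$ be non-empty, with $|N_i(x)|\geq(p_i+\delta)|V|$ for all $x\in X_0$ and $i\in A$. Then there are cliques $S_j$ in color $j$, possibly empty, such that
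\begin{equation}\label{e:book}
\sum_{j\in[r]}\tau_j|S_j|+\sum_{i\in A}\beta_i\log|N_i(S_i)|\geq\log|X_0|+\sum_{i\in A}\beta_i\log|V|-\delta n.
\end{equation}
\end{lem}

\begin{proof}
We first outline the argument. We choose a state of the algorithm whose score is almost maximal, and we are done unless its reservoir $X$ is large. In that case we use maximality three times.
\begin{itemize}
\item The degrees and the weights are almost regular.
\item The density changes $Z_i$ have exponential tails, as otherwise a density increment step would increase the score.
\item No step in any color increases the score. In the limit this contradicts \eqref{e:rule}.
\end{itemize}

Suppose that there are counterexamples for arbitrarily large $n$. Asymptotic notation refers to $n\to\infty$ along these values. Let
$$M=n^{1/2},\qquad\eps=n^{-1/10},\qquad L=n^{1/9},\qquad q_i=\frac{M}{M-\beta_i}.$$
For a probability measure $\nu$ on $V$ let $h_i(\nu)=-M\log\|\nu\|_{q_i}$, where $\|\nu\|_q^q=\sum_v\nu(v)^q$. As $1-1/q_i=\beta_i/M$, H\"older's inequality gives
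$$0\leq h_i(\nu)\leq\beta_i\log|\supp\nu|,$$
with equality on the right when $\nu$ is uniform on its support.

A \emph{candidate} consists of cliques $S_j$ in color $j$ for $j\in[r]$, a non-empty set $X\subseteq\bigcap_jN_j(S_j)$, and probability measures $\nu_i$ supported in $N_i(S_i)$ for $i\in A$, such that the \emph{excess}
$$e_i(x)=\nu_i(N_i(x))-p_i$$
is positive for all $x\in X$ and $i\in A$. Let $W(x)=\prod_{i\in A}e_i(x)^M$ and $W(X)=\sum_{x\in X}W(x)$. The \emph{spread} and the \emph{score} of the candidate are
\begin{align*}
\Delta&=\sum_{i\in A}\Bigl(\osc_XM\log e_i+\osc_{\supp\nu_i}\log\nu_i\Bigr),\\
\Phi&=\log W(X)+\sum_{i\in A}h_i(\nu_i)+\sum_{j\in[r]}\tau_j|S_j|-\eps\Delta.
\end{align*}
Every score is at most $O(n)$. Fix a candidate whose score is within $1/n$ of the supremum. Comparing it with the candidate formed by empty cliques, the set $X_0$ and uniform measures on $V$, we get
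\begin{equation}\label{e:start}
\Phi\geq\log|X_0|+\sum_{i\in A}\beta_i\log|V|-O(M).
\end{equation}
As $W(X)\leq|X|$, this implies \eqref{e:book} if $|X|\leq e^{\delta n/2}$. We may therefore assume that $|X|>e^{\delta n/2}$.

\begin{claim}\label{c:flat}
$\Delta\leq L$.
\end{claim}

\begin{proof}
By \eqref{e:start} we have $\eps\Delta=O(n)$, so $\Delta\leq n^2$. Fix $i\in A$. For $g:V\to\bb{R}_{\geq0}$, write $g(U)=\sum_{v\in U}g(v)$ and let
$$\Psi(g)=\Bigl(\sum_{x\in X}\bigl(g(N_i(x))-p_ig(V)\bigr)_+^M\prod_{l\in A\setminus\{i\}}e_l(x)^M\Bigr)^{1/M}.$$
The function $\Psi$ is homogeneous and subadditive, and
$$\log W(X)+h_i(\nu_i)=M\log\bigl(\Psi(\nu_i)/\|\nu_i\|_{q_i}\bigr).$$
Write $\nu_i$ as a sum of $J\leq n^2+1$ functions $g_t$ with disjoint supports, on each of which $\log\nu_i$ varies by at most $1$. By H\"older's inequality $\sum_t\|g_t\|_{q_i}\leq J^{\beta_i/M}\|\nu_i\|_{q_i}$. Hence for some $t$
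$$\frac{\Psi(g_t)}{\|g_t\|_{q_i}}\geq J^{-\beta_i/M}\frac{\Psi(\nu_i)}{\|\nu_i\|_{q_i}}.$$
Replace $\nu_i$ by $g_t/g_t(V)$, and delete from $X$ the vertices whose excess is no longer positive. Doing this for each $i$ in turn decreases $\Phi+\eps\Delta$ by $O(\log n)$.

We still have $W(X)\geq e^{-O(n)}$. The vertices with $W(x)\geq W(X)/(2|V|)$ carry at least half of the weight, and they satisfy $-O(n)\leq M\log e_i(x)\leq0$ for all $i$. Thus some subset of $X$ of weight at least $n^{-O(1)}W(X)$ has $\osc M\log e_i\leq1$ for all $i$. Passing to it gives a candidate with spread at most $2|A|$ and score at least $\Phi+\eps\Delta-O(\log n)$, where $\Phi$ and $\Delta$ refer to the original candidate. By maximality $\eps\Delta=O(\log n)$, and the claim follows.
\end{proof}

We now describe the reweighting. For $i\in A$ and $x\in X$ let $d_i(x)=\nu_i(N_i(x))$, and let $w_{i,x}:V\to\bb{R}$ equal $1/d_i(x)-1$ on $N_i(x)$ and $-1$ elsewhere. This function is bounded and has mean zero under $\nu_i$. Inner products of such functions are taken in $L^2(\nu_i)$. Fix any $x_0\in X$, let $s_i=Md_i(x_0)/e_i(x_0)\geq M$, and define
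$$Z_i(x,x')=s_i\langle w_{i,x},w_{i,x'}\rangle.$$
Let $\gamma_i$ be $\log\nu_i$ minus its mean under $\nu_i$, and let $\xi_i(x)=\langle w_{i,x},\gamma_i\rangle$. By Claim~\ref{c:flat} we have $|\gamma_i|\leq L$ on $\supp\nu_i$, so $\xi_i(x)=O(L)$.

For a fixed $a\in[0,1]$, to \emph{tilt $\nu_i$ towards $x$ with strength $a$} is to replace it by the probability measure $\nu_i'=(1+aw_{i,x})\nu_i$. This increases the oscillation of $\log\nu_i$ on its support by $O(1)$. If $a=1$ then $\nu_i'$ is supported in $N_i(x)$.

We have $\nu_i'(N_i(x'))=d_i(x')(1+a\langle w_{i,x},w_{i,x'}\rangle)$. By Claim~\ref{c:flat}, $Md_i(x')/e_i(x')=(1+O(L/M))s_i$ for all $x'\in X$. So the new excess is
\begin{equation}\label{e:excess}
e_i'(x')=e_i(x')\Bigl(1+(1+o(1))\frac{aZ_i(x,x')}{M}\Bigr).
\end{equation}
Next, with $t=q_i-1$ and $w=w_{i,x}$,
$$\frac{\|\nu_i'\|_{q_i}^{q_i}}{\|\nu_i\|_{q_i}^{q_i}}=\frac{\E_{\nu_i}\bigl[e^{t\gamma_i}(1+aw)^{1+t}\bigr]}{\E_{\nu_i}e^{t\gamma_i}}=1+t\bigl(I(d_i(x),a)+a\xi_i(x)\bigr)+O(t^2L^2),$$
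because $\E_{\nu_i}(1+aw)\log(1+aw)=I(d_i(x),a)$. As $Mt/q_i=\beta_i$ and $d_i(x)\geq p_i$, it follows that
\begin{equation}\label{e:entropy}
h_i(\nu_i')\geq h_i(\nu_i)-\beta_i\bigl(I(p_i,a)+|\xi_i(x)|\bigr)-o(1).
\end{equation}
The error terms in \eqref{e:excess} and \eqref{e:entropy} are uniform in $x$ and $x'$.

Let $\pi$ be the probability measure on $X$ proportional to $W$.

\begin{claim}\label{c:tails}
Let $x\in X$, let $B\subseteq A$, and let $t_i\geq0$ for $i\in B$. The set $X'$ of vertices $x'\in X$ such that $t_i\leq Z_i(x,x')<t_i+1$ for all $i\in B$ satisfies
$$\pi(X')\leq\exp\Bigl(O\Bigl(1+\sum_{i\in A}|\xi_i(x)|\Bigr)\Bigr)\prod_{i\in B}\Bigl(1+\frac{t_i}{M}\Bigr)^{-(1-o(1))M},$$
uniformly in $x$ and the $t_i$.
\end{claim}

\begin{proof}
Assume that $X'\neq\emptyset$. Replace $X$ by $X'$, and tilt $\nu_i$ towards $x$ with strength $1$ for each $i\in B$. Let $m_i=M\log(1+t_i/M)$. By \eqref{e:excess} the result is a candidate, and $M\log(e_i'/e_i)=(1+o(1))m_i+O(1)$ on $X'$ for $i\in B$. In particular the spread increases by at most $O(1)+o(1)\sum_{i\in B}m_i$. Using \eqref{e:entropy}, the score changes by at least
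$$\log\pi(X')+(1-o(1))\sum_{i\in B}m_i-O\Bigl(1+\sum_{i\in A}|\xi_i(x)|\Bigr).$$
By maximality this is at most $1/n$.
\end{proof}

If $x$ and $x'$ are independent and identically distributed on $X$, then, as observed in~\cite{BBC},
\begin{equation}\label{e:moments}
\E\prod_{i\in A}Z_i(x,x')^{m_i}=\prod_{i\in A}s_i^{m_i}\cdot\Bigl\|\E\bigotimes_{i\in A}w_{i,x}^{\otimes m_i}\Bigr\|^2\geq0
\end{equation}
for all non-negative integers $m_i$. In particular $\E|Z_i|^m\leq2\E(Z_i)_+^m$ for odd $m$.

We use this to show that $\xi_i(x)$ is usually negligible. Let $x$ and $x'$ have distribution $\pi$. Claim~\ref{c:tails} with $B=\{i\}$, together with the bound $\xi_l(x)=O(L)$ for all $l\in A$, gives $\E(Z_i)_+^3=O(L^3)$. Hence $\E Z_i^2=O(L^2)$. By the Cauchy--Schwarz inequality,
$$\E\,\xi_i(x)^2=\bigl\langle\gamma_i\otimes\gamma_i,\E\,w_{i,x}\otimes w_{i,x}\bigr\rangle\leq L^2\cdot\frac{(\E Z_i^2)^{1/2}}{s_i}=O(L^3/M)=O(n^{-1/6}).$$
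So the set $X^*$ of vertices $x\in X$ with $|\xi_i(x)|\leq n^{-1/20}$ for all $i\in A$ has $\pi(X^*)=1-o(1)$.

From now on let $x$ and $x'$ be independent, with distribution $\pi$ conditioned on $X^*$. By Claim~\ref{c:flat} we have $\pi(v)\leq e^L/|X|$ for all $v$, so $x\neq x'$ with probability $1-o(1)$. By Claim~\ref{c:tails} and \eqref{e:moments}, every absolute moment of every $Z_i(x,x')$ is bounded as $n\to\infty$. Passing to a subsequence, we may assume that the vector $Z(x,x')=(Z_i(x,x'))_{i\in A}$ and the color of the edge $xx'$ converge jointly in distribution to a pair $(Z^*,\chi)$. All moments converge as well.

\begin{claim}\label{c:positive}
The vector $Z^*$ is positive.
\end{claim}

\begin{proof}
Its mixed moments are non-negative by \eqref{e:moments}. Summing the bound in Claim~\ref{c:tails} over unit boxes and passing to the limit gives
$$\bb{P}(Z_i^*>t_i\text{ for all }i\in B)=O\bigl(e^{-\sum_{i\in B}t_i}\bigr)$$
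for all $B\subseteq A$ and $t_i\geq0$. Thus $S=\sum_iZ_i^*$ satisfies $\E e^{cS}<\infty$ for $0<c<1$.

The exponential function dominates each of its Taylor polynomials of odd degree. So the series $\sum_mc^m\E S^m/m!$, whose terms are non-negative, has sum at most $\E e^{cS}$. Expanding each $S^m$ and keeping only the monomials in which every exponent is even, we obtain $\E\prod_i\cosh(cZ_i^*)\leq\E e^{cS}<\infty$, as required.
\end{proof}

It remains to consider the steps which extend the cliques. Let
$$u_j=\exp\Bigl(-\tau_j+\sum_{i\in A}\beta_iI(p_i,a_{ji})\Bigr).$$
Fix $j\in[r]$ and $T>0$. Given $x\in X^*$, let
$$X'=\{x'\in X\cap N_j(x):|Z_i(x,x')|<T\text{ for all }i\in A\}.$$
If $X'\neq\emptyset$, add $x$ to $S_j$, replace $X$ by $X'$, and tilt each $\nu_i$ towards $x$ with strength $a_{ji}$. For large $n$ the result is a candidate. Indeed, the excesses stay positive by \eqref{e:excess}, and if $j$ is active then the new measure $\nu_j'$ is supported in $N_j(x)$, since $a_{jj}=1$. The spread increases by $O_T(1)$, which changes the score by $o(1)$. So \eqref{e:excess}, \eqref{e:entropy} and maximality give
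$$\sum_{x'\in X'}\pi(x')e^{\bl{a}_j\cdot Z(x,x')}\leq(1+o(1))u_j.$$
This also holds if $X'=\emptyset$. Averaging over $x$, and letting first $n\to\infty$ and then $T\to\infty$, we obtain $\E\bigl[1_{\chi=j}\,e^{\bl{a}_j\cdot Z^*}\bigr]\leq u_j$. By Claim~\ref{c:positive} and \eqref{e:rule},
$$1\leq\E\min_j\kappa_je^{\bl{a}_j\cdot Z^*}\leq\sum_j\kappa_j\E\bigl[1_{\chi=j}\,e^{\bl{a}_j\cdot Z^*}\bigr]\leq\sum_j\kappa_ju_j,$$
contradicting \eqref{e:step}.
\end{proof}

\section{Optimizing the exponents}\label{s:opt}

We say that $\bl{\lambda}\in\bb{R}_{>0}^r$ is \emph{admissible} if $\log R(\bl{k})\leq\bl{\lambda}\cdot\bl{k}+o(|\bl{k}|)$. By induction from $R(\bl{k})\leq\sum_jR(\bl{k}-\bl{1}_j)$, we have $R(\bl{k})\leq e^{\bl{\lambda}\cdot\bl{k}}$ whenever $\sum_je^{-\lambda_j}\leq1$. We call such vectors \emph{trivial}.

In proving that $\bl{\lambda}$ is admissible, we can pass to the neighborhood of any vertex which sees more than an $e^{-\lambda_j}$ fraction of the vertices in color $j$. So we only need to consider densities in
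$$P(\bl{\lambda})=\Bigl\{\bl{p}\in\bb{R}^r:\sum_jp_j=1,\ 0\leq p_j\leq e^{-\lambda_j}\text{ for all }j\Bigr\}.$$
The next theorem makes this precise. The vectors in it may depend on each other in a circular way.

\begin{thm}\label{t:general}
Let $\Lambda\subseteq\bb{R}_{>0}^r$ be finite. Suppose that for every non-trivial $\bl{\lambda}\in\Lambda$ there are a rule, numbers $\beta_i>0$ and vectors $\bl{\mu}^i\in\Lambda$ for $i\in A$, and a vector $\bl{\rho}\in\bb{R}_{\geq0}^r$, such that
\begin{enumerate}
\item[(a)] $\bl{\rho}+\sum_{i\in A}\beta_i\bl{\mu}^i\leq\bigl(1+\sum_{i\in A}\beta_i\bigr)\bl{\lambda}$ coordinatewise, and
\item[(b)] every $\bl{p}\in P(\bl{\lambda})$ has $p_i>0$ for $i\in A$ and satisfies \eqref{e:step}, where $\tau_j=\rho_j+\beta_j\mu^j_j$ for active $j$ and $\tau_j=\rho_j$ for passive $j$.
\end{enumerate}
Then every vector in $\Lambda$ is admissible.
\end{thm}

\begin{proof}
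Let $D(n)$ be the maximum of $\log R(\bl{k})-\bl{\lambda}\cdot\bl{k}$ over $\bl{\lambda}\in\Lambda$ and $|\bl{k}|\leq n$. Suppose for a contradiction that $D(n)\geq\eta n$ for some $\eta>0$ and infinitely many $n$. For each such $n$ choose $\bl{\lambda}$ and $\bl{k}$ attaining the maximum. Then $\bl{\lambda}$ is non-trivial and every $k_j$ is at least $2$. Passing to a subsequence, we assume that $\bl{\lambda}$ does not depend on $n$.

Take a coloring of the complete graph on a set $V$ of $N=R(\bl{k})-1\leq r^n$ vertices which has no $K_{k_j}$ in color $j$ for any $j$. Note that $N\to\infty$. For every vertex $v$ and color $j$,
$$|N_j(v)|<R(\bl{k}-\bl{1}_j)\leq e^{\bl{\lambda}\cdot\bl{k}-\lambda_j+D(n)}=e^{-\lambda_j}(N+1).$$
By the pigeonhole principle there is a set $X_0$ of at least $N/n^r$ vertices on which each $|N_j(v)|/N$ varies by at most $1/n$. Along a further subsequence these densities converge to a point $\bl{p}^*\in P(\bl{\lambda})$. By (b) and continuity we can choose $0<\delta<\eta$ so that the numbers $p_i=p_i^*-2\delta$ for $i\in A$ are positive and satisfy \eqref{e:step}.

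For large $n$, Lemma~\ref{l:book} gives cliques $S_j$ satisfying \eqref{e:book}. We have $|S_j|<k_j$ for all $j$. For $i\in A$ we also have
$$\log|N_i(S_i)|\leq\log R(\bl{k}-|S_i|\bl{1}_i)\leq\bl{\mu}^i\cdot\bl{k}-\mu^i_i|S_i|+D(n).$$
Let $\beta=\sum_i\beta_i$. By the definition of $\tau_j$ and (a), the left side of \eqref{e:book} is at most
$$\bl{\rho}\cdot\bl{k}+\sum_{i\in A}\beta_i\bl{\mu}^i\cdot\bl{k}+\beta D(n)\leq(1+\beta)\bl{\lambda}\cdot\bl{k}+\beta D(n).$$
The right side of \eqref{e:book} is at least
$$(1+\beta)(\bl{\lambda}\cdot\bl{k}+D(n))-\delta n-O(\log n).$$
Thus $D(n)\leq\delta n+O(\log n)$, a contradiction.
\end{proof}

We now derive our main result. It uses three vectors, suited to the cases in which three, two or one of the numbers $k_j$ are large.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\Lambda$ consist of
$$\bl{\lambda}^{(3)}=(1.0225,1.0225,1.0225),\quad\bl{\lambda}^{(2)}=(1.95,0.7604,0.7604),\quad\bl{\lambda}^{(1)}=(1.7,1.7,0.384)$$
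and all vectors obtained from them by permuting coordinates. As $3\cdot1.0225=3.0675<\log21.5$, it suffices to show that $\bl{\lambda}^{(3)}$ is admissible.

By symmetry we need to check the conditions of Theorem~\ref{t:general} only for the three displayed vectors. In each case $P(\bl{\lambda})$ is a triangle, and at each of its vertices two of the bounds $p_j\leq e^{-\lambda_j}$ hold with equality. The left side of \eqref{e:step}, which we denote by $\Sigma(\bl{p})$, is convex and non-increasing in each coordinate. So it is enough to bound $\Sigma$ at the vertices, and we may round their coordinates down. We use the values of $I$ given in Appendix~\ref{s:app}.

\vskip 5pt
\noindent\emph{The vector $\bl{\lambda}^{(1)}$.} Use Lemma~\ref{l:rules}(1) with $A=\{3\}$ and
$$\beta_3=0.6,\qquad\bl{\mu}^3=\bl{\lambda}^{(3)},\qquad\bl{\rho}=(2.1,2.1,0).$$
Condition (a) reads $(2.7135,2.7135,0.6135)\leq(2.72,2.72,0.6144)$. We have $\bl{\tau}=(2.1,2.1,0.6135)$ and $p_3\geq1-2e^{-1.7}>0.6346$, so
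$$\Sigma(\bl{p})\leq2\cdot1.03\,e^{-1.998}+1.006\,e^{-0.340}<0.996.$$

\noindent\emph{The vector $\bl{\lambda}^{(2)}$.} Use Lemma~\ref{l:rules}(2) with $A=\{2,3\}$ and
$$\beta_2=\beta_3=1.35,\quad\bl{\mu}^2=(1.7,1.7,0.384),\quad\bl{\mu}^3=(1.7,0.384,1.7),\quad\bl{\rho}=(2.625,0,0).$$
Condition (a) reads $(7.215,2.8134,2.8134)\leq(7.215,2.81348,2.81348)$. We have $\bl{\tau}=(2.625,2.295,2.295)$. At each vertex of the triangle one of $p_2,p_3$ is at least $0.4674$ and the other is at least $0.3902$, so
$$\Sigma(\bl{p})\leq1.094\,e^{-2.170}+1.181\bigl(e^{-0.899}+e^{-1.104}\bigr)<0.998.$$

\noindent\emph{The vector $\bl{\lambda}^{(3)}$.} Use Lemma~\ref{l:rules}(3) with $\bl{\rho}=\bl{0}$ and $\beta_i=2.53$ for all $i$. Let $\bl{\mu}^i$ be the permutation of $\bl{\lambda}^{(2)}$ with $1.95$ in position $i$. Condition (a) holds since
$$2.53\cdot3.4708<8.782<8.59\cdot1.0225.$$
We have $\tau_j=4.9335$ for all $j$. At each vertex of the triangle two coordinates are at least $0.3596$ and the third is at least $0.2806$, so
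$$\Sigma(\bl{p})\leq\frac{e^{-1.242}+2e^{-1.786}}{0.63}<0.991.$$

Theorem~\ref{t:general} now shows that $\bl{\lambda}^{(3)}$ is admissible.
\end{proof}

\section{Splitting one of the colors}\label{s:multi}

The first rule in Lemma~\ref{l:rules} allows any number of passive colors, with constants that do not depend on that number. This is all that Theorem~\ref{t:multi} requires.

\begin{proof}[Proof of Theorem~\ref{t:multi}]
Number the colors $0,1,\dots,c$, where color $0$ corresponds to $k$. Fix positive numbers $\theta_1,\dots,\theta_c$ with sum $1$. For $1\leq j\leq c$ let
\begin{align*}
\lambda_0&=\log1.78,&\mu_0&=1.4,&\rho_0&=0,\\
\lambda_j&=\log2.134-\log\theta_j,&\mu_j&=0.284-\log\theta_j,&\rho_j&=1.089-\log\theta_j.
\end{align*}
We apply Theorem~\ref{t:general} to $\Lambda=\{\bl{\lambda},\bl{\mu}\}$. The vector $\bl{\mu}$ is trivial, as $e^{-1.4}+e^{-0.284}<1$. For $\bl{\lambda}$ we use Lemma~\ref{l:rules}(1) with $A=\{0\}$, $\beta_0=0.7$ and $\bl{\mu}^0=\bl{\mu}$.

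Condition (a) amounts to $0.98\leq1.7\log1.78$ and $1.2878\leq1.7\log2.134$, and both hold. Every $\bl{p}\in P(\bl{\lambda})$ has $p_0\geq1-1/2.134>0.5313$. So the left side of \eqref{e:step} is at most
$$1.006\,e^{-0.537}+1.03\,e^{-0.918}\sum_j\theta_j<0.9994,$$
which gives (b). Thus $\bl{\lambda}$ is admissible, that is,
$$R(k,\ell_1,\dots,\ell_c)\leq(1.78)^k(2.134)^\ell\prod_j\theta_j^{-\ell_j}\cdot e^{o(k+\ell)}.$$
For every $\eta>0$ there is a finite set of vectors $\bl{\theta}$ such that, for every $\bl{\ell}$, one of them satisfies $\theta_j\geq e^{-\eta}\ell_j/\ell$ for all $j$. For this vector $\prod_j\theta_j^{-\ell_j}\leq e^{\eta\ell}\Theta(\bl{\ell})$. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\appendix

\section{Numerical values}\label{s:app}

The table lists the values of $I$ used in Sections~\ref{s:opt} and~\ref{s:multi}, rounded up.
\[
\begin{array}{cccc}
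\toprule
p&I(p,1)&a&I(p,a)\\
\midrule
0.6346&0.4548&0.7&0.1696\\
0.3902&0.9411&0.4&0.1211\\
&&0.5&0.1901\\
0.4674&0.7606&0.4&0.0924\\
&&0.5&0.1463\\
0.2806&1.2709&1/3&0.1270\\
0.3596&1.0228&1/3&0.0940\\
0.5313&0.6325&0.7&0.2441\\
\bottomrule
\end{array}
\]
The exponents $\tau_j-\sum_i\beta_iI(p_i,a_{ji})$ are bounded from below as follows.
\begin{align*}
\bl{\lambda}^{(1)}:\quad&2.1-0.6\cdot0.1696>1.998,\\
&0.6135-0.6\cdot0.4548>0.340;\\[1mm]
\bl{\lambda}^{(2)}:\quad&2.625-1.35\,(0.1901+0.1463)>2.170,\\
&2.295-1.35\,(0.9411+0.0924)>0.899,\\
&2.295-1.35\,(0.7606+0.1211)>1.104;\\[1mm]
\bl{\lambda}^{(3)}:\quad&4.9335-2.53\,(1.2709+0.0940+0.0940)>1.242,\\
&4.9335-2.53\,(1.0228+0.0940+0.1270)>1.786;\\[1mm]
\text{Section~\ref{s:multi}}:\quad&0.98-0.7\cdot0.6325>0.537,\\
&1.089-0.7\cdot0.2441>0.918.
\end{align*}
In the last line the term $-\log\theta_j$ of $\tau_j$ is omitted.

\end{document}
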